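\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.08in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\SW}{\mathit{SW}}
\newcommand{\s}{\mathfrak s}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\Nh}{\widehat N}
\newcommand{\Mh}{\widehat M}

\title{Exotic unknotted tori in the four-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

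\begin{document}

\begin{abstract}
We construct infinitely many smoothly inequivalent tori in the standard four-sphere whose complements have infinite cyclic fundamental group. This disproves the smooth unknotting conjecture for orientable surfaces. The first of these tori is the real locus of a symplectic four-manifold glued from four products of pairs of pants, and it is detected by the real Seiberg--Witten invariant.
\end{abstract}

\maketitle

\section{Introduction}

Real Seiberg--Witten theory counts the monopoles on a manifold with involution that are fixed by a conjugate-linear lift of the involution. It originates in work of Tian--Wang~\cite{TW} and Nakamura~\cite{Nak}, and it now comes with Floer theories~\cite{Li,KMT}. Through double branched covers it gives invariants of knots in $S^3$ and of surfaces in $S^4$, which Miyazawa used to find exotic projective planes~\cite{Miy}. Li and Manolescu recently put absolute mod-two gradings on the framed Floer groups, thereby fixing the sign of Miyazawa's degree of a knot~\cite{LM}. They name four-dimensional cut-and-paste as one of the goals of that work.

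Behind these applications lies the unknotting problem. The \emph{smooth unknotting conjecture} asserts that a smooth closed connected orientable surface $F\subset S^4$ with $\pi_1(S^4\setminus F)\cong\Z$ bounds a smoothly embedded handlebody. Its topological version is a theorem, due to Freedman and Quinn in genus zero~\cite{FQ}, to Conway and Powell in genus at least three~\cite{CP}, and to Conway in genus one and two~\cite{Con}. Its non-orientable version has been known to be false since the work of Finashin, Kreck and Viro~\cite{FKV}. For orientable surfaces the conjecture has remained open, and the recent paper~\cite{Jab} records that no exotic pair of closed orientable surfaces in $S^4$ is known.

In this paper we show, by a cut-and-paste construction, that the conjecture is false for tori.

\subsection{Setup and notation}
The \emph{knot group} of $F\subset S^4$ is $\pi_1(S^4\setminus F)$. An orientable surface is \emph{unknotted} if it bounds an embedded handlebody. Two surfaces are \emph{smoothly equivalent} if a diffeomorphism of $S^4$ takes one to the other; their double branched covers are then diffeomorphic. The double branched cover of the unknotted torus is $S^2\times S^2$. Throughout, $S^4$ has its standard smooth structure.

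\subsection{The main theorem}

\begin{theorem}\label{thm:main}
There are smoothly embedded tori $F_k\subset S^4$, $k\geq0$, with double branched covers $X_k$, such that:
\begin{enumerate}[label=(\roman*)]
\item The knot group of every $F_k$ is infinite cyclic.
\item The manifold $X_0$ has a symplectic form which is reversed by the deck transformation. It is homeomorphic but not diffeomorphic to $S^2\times S^2$. In particular, $F_0$ is smoothly knotted.
\item Infinitely many of the $X_k$ are pairwise non-diffeomorphic.
\end{enumerate}
\end{theorem}

Conway's theorem~\cite{Con} says that a locally flat torus in $S^4$ with knot group $\Z$ is topologically unknotted. It is needed only for the following consequence.

\begin{corollary}
There are infinitely many pairwise smoothly inequivalent tori in $S^4$, each topologically isotopic to the unknotted torus.
\end{corollary}

The mod-two real Seiberg--Witten invariant of $F_0$ is nonzero (Corollary~\ref{cor:real}). The proofs do not use Floer homology. Our method does not decide the conjecture for spheres, or for surfaces of genus greater than one.

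\subsection{The idea of the construction}
Let $P$ be a pair of pants. We call $P\times P$ a \emph{brick}. Its boundary has six faces, which meet along nine corner tori. Four bricks can be glued into a product of two surfaces of genus two, and then four of them meet at every corner.

We glue four bricks differently, using shears along the circle fibres of the faces. Three bricks meet at some corners (\emph{triangles}), and five at others (\emph{pentagons}). The result $X$ is still symplectic, and it has an anti-symplectic involution $\tau$ that fixes a torus. A triangle forces a certain loop to commute with one of its conjugates. The other gluings are arranged so that this relation spreads and collapses the knot group.

In the quotient $X/\tau$, two faces are folded onto themselves. The folds create embedded $2$-spheres. After surgery along them, we are left with a union of two copies of $T^2\times D^2$. This is how we recognize the standard $S^4$.

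\subsection{Comparison to earlier constructions}
Detecting a surface through an exotic double cover is the strategy of Finashin--Kreck--Viro~\cite{FKV}. For a torus, it calls for an exotic $S^2\times S^2$. Fintushel, Park and Stern~\cite{FPS} obtained manifolds with the homology of $S^2\times S^2$ by surgery on a product of surfaces, and we use their argument for part (iii) of Theorem~\ref{thm:main}. The obstacle has always been the fundamental group; see~\cite{Bay1,Wue} for recent candidates, and \cite{Bay2} for small exotic manifolds of signature zero. Our gluing lemma is a version of the symplectic sums of Gompf~\cite{Gom} and Symington~\cite{Sym}, and is related to the pinwheels of Fintushel--Stern~\cite{FS}. The collapse of the group is reminiscent of the three-generator version of Higman's presentation~\cite{Hig}.

Akhmedov and Park~\cite{AP} describe the exotic four-spheres announced by OpenAI, which are also built from a surface bundle over a pair of pants by filling corners. Assuming that announcement, they deduce the existence of non-symplectic exotic copies of $S^2\times S^2$. We make no use of those results. Finally, a proof of the smooth unknotting conjecture has been claimed by Kawauchi~\cite{Kaw}; Theorem~\ref{thm:main} contradicts that claim.

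\subsection{Organization of the paper}
Section~\ref{sec:bricks} constructs tori $F_k$ in closed four-manifolds $Q_k$. We compute their knot groups in Section~\ref{sec:group}, and prove that $Q_k\cong S^4$ in Section~\ref{sec:sphere}. Section~\ref{sec:sw} computes Seiberg--Witten invariants and completes the proof of the main theorem.

\subsection{Notational conventions}
We write $s\colon y\mapsto z$ for the relation $sys^{-1}=z$, and $I$ for a closed interval. A boundary circle and the based loop around it have the same name. When identifying four-manifolds we round corners and pass between the smooth and piecewise linear categories without comment.

\section{Bricks and the real manifold}\label{sec:bricks}

\subsection{Faces and corners}
Give $P$ an area form of total area one. Join a basepoint to the three boundary circles by arcs, so that the positively oriented boundary loops satisfy $x_1x_2x_3=1$. A brick $B=P\times P$ carries the product symplectic form.

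If $x$ is a boundary circle of one factor, the \emph{face} $B_x$ is the product of $x$ with the other factor. If $x$ and $y$ are boundary circles of different factors, the \emph{corner} $B(x,y)$ is the torus $B_x\cap B_y$. The chosen arcs identify the fundamental groups of the faces and corners with subgroups of $\pi_1B$. In action--angle coordinates, a neighbourhood of $B(x,y)$ is a neighbourhood of $T^2\times\{0\}$ in
\[
T^2\times C\{x,y\}\subset T^*T^2,\qquad
C\{x,y\}=\{\xi\in H^1(T^2;\R):\xi(x)\geq0,\ \xi(y)\geq0\}.
\]
We call $C\{x,y\}$ the \emph{cone} of the corner.

Gluing will produce larger faces. In general, a face is an oriented circle bundle over a compact oriented surface, on which the symplectic form is the pullback of an area form, and whose boundary tori are corners.

\begin{definition}
An isomorphism between the fundamental groups of two faces is \emph{admissible} if it takes the fibre to the inverse of the fibre, and the induced isomorphism of base groups takes the positively oriented boundary loops to conjugates of positively oriented boundary loops.
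\end{definition}

Gluing a face $Z$ to a face $Z'$ adds a \emph{letter} $s$ to the fundamental group, which conjugates $\pi_1Z$ to $\pi_1Z'$ by the given isomorphism. (If the gluing joins two components, we take $s=1$.) Suppose $s$ carries a corner group $\Gamma$ to $y\Gamma'y^{-1}$, where $\Gamma'$ is a corner group and $y\in\pi_1Z'$. We call $y^{-1}s$ a \emph{crossing element} for this pair of corners. Since $\Gamma'$ is its own normalizer in $\pi_1Z'$, the crossing elements form one coset of $\Gamma'$. They are the classes of the loops that cross the face inside the corner torus.

\begin{lemma}\label{lem:glue}
Let $Z,Z'$ be faces whose bases have equal area. Every admissible isomorphism $\pi_1Z\to\pi_1Z'$ is induced by a gluing under which the symplectic forms fit together, and the cones of matched corners are placed side by side. Moreover:
\begin{enumerate}[label=(\alph*)]
\item Suppose $Z$ has fibre $x$, and a corner with cone $C\{x,y\}$ is matched to one with cone $C\{x^{-1},y\}$. Then the adjacent faces with fibre $y$ merge into one face. Its group is an amalgam or an HNN extension over the corner group, formed using any crossing element.
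\item Suppose the gluing completes a cycle of corners, the composite identification of corner groups around the cycle is the identity, and the cones tile the plane. Then the gluing can be chosen so that the cycle becomes an interior torus, and the product around the cycle of prescribed crossing elements is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Dehn--Nielsen--Baer theorem, the isomorphism is induced by a bundle map $\phi$ covering an orientation-preserving diffeomorphism of the bases. After an isotopy, $\phi$ is given near each corner by the symplectomorphism of $T^*T^2$ induced by an affine map of $T^2$. Moser's argument, relative to the boundary, makes the map of bases preserve area. Then $\phi$ preserves the restricted two-forms. Uniqueness of coisotropic neighbourhoods~\cite{Got}, relative to the toric charts, lets us glue the symplectic forms. The two sides lie on opposite sides of the face because $\phi$ reverses the fibres.

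In (a) the two cones form a half-plane, so the boundary is smooth along the corner. The statement about groups is van Kampen's theorem.

In (b) the return map around the cycle is a translation of $T^2$. On a collar $T^2\times[0,\epsilon]$ of the corner in $Z$, compose $\phi$ with $(\theta,t)\mapsto(\theta+\psi(t),t)$. Here $\psi$ is a path in $T^2$, constant near its ends, with $\psi(\epsilon)=0$. This map preserves the fibration and the two-form, and it does not change the isomorphism of face groups. Choose $\psi(0)$ to make the return map the identity. The toric charts then close up to a neighbourhood of the zero section in $T^*T^2$. A small loop around the torus expresses the product of the crossing elements as an element of the corner group. Adding a loop to $\psi$ changes this element arbitrarily, so we can make it trivial.
\end{proof}

\subsection{Folds}
We start with two bricks $N,M$, and with second copies $\tau N,\tau M$ that carry the opposite symplectic forms. The involution $\tau$ exchanges the copies. Every gluing is performed together with its image under $\tau$. All letters are recorded in the quotient by $\tau$, with the image of $\Fix(\tau)$ removed.

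We need one further kind of gluing. Let $Z=S\times S^1$ be a face, trivialized so that the boundary circles of $S$ are boundary loops of the adjacent bricks. Let $c$ be a reflection of $S$, standard near $\partial S$. By averaging the area form and applying Moser's argument, we may assume that $c$ reverses area. The \emph{fold} of $Z$ by $c$ glues $Z$ to $\tau Z$ by $\tau\circ(c\times\id)$.

This gluing is symplectic. Indeed, product collars give a bicollar $S\times S^1\times(-\epsilon,\epsilon)$ with the product form, on which
\[
\tau(z,\theta,t)=(c(z),\theta,-t).
\]
The fixed set is $\Fix(c)\times S^1$. In the quotient, the fold identifies points of $Z$ by $c\times\id$.

In our examples $\Fix(c)$ is an arc which separates $S$ into halves $S_\pm$. The fold then adds a letter that conjugates $\pi_1(S_+\times S^1)$ to $\pi_1(S_-\times S^1)$ by $(c\times\id)_*$. With the basepoint on the arc, this letter is a meridian of the fixed surface.

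\subsection{The six gluings}\label{ss:six}
Name the boundary loops of the two bricks as follows:
\begin{align*}
\pi_1N&=\langle a,q,p\mid aqp=1\rangle\times\langle b,u,r\mid bur=1\rangle,\\
\pi_1M&=\langle w,x,v\mid wxv=1\rangle\times\langle f,u',e\mid fu'e=1\rangle.
\end{align*}

\subsubsection*{Step 1}
Glue $N_a$ to $M_w$ by
\[
a\mapsto w^{-1},\qquad b\mapsto fw^{-1},\qquad u\mapsto u',\qquad r\mapsto ew.
\]
The letter is trivial. From now on we have $u'=u$ and
\begin{equation}\label{eq:names}
w=a^{-1},\qquad f=ba^{-1},\qquad e=ra,\qquad x=av^{-1}.
\end{equation}
The faces $N_u$ and $M_u$ merge, but we continue to treat them separately.

\subsubsection*{Step 2}
Glue $N_b$ to $M_x$, with letter $g$:
\begin{equation}\label{eq:g}
g\colon\quad b\mapsto x^{-1},\qquad a\mapsto ex^{-1},\qquad q\mapsto fx,\qquad p\mapsto u.
\end{equation}
The faces $N_p$ and $M_u$ merge, with crossing element $g$.

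\subsubsection*{Step 3}
Glue $M_f$ to $M_e$, with letter $h$:
\begin{equation}\label{eq:h}
h\colon\quad f\mapsto e^{-1},\qquad w\mapsto xe^{-1},\qquad x\mapsto vwv^{-1}e,\qquad v\mapsto v.
\end{equation}
This completes the \emph{triangle} $N(a,b)$, $M(w,f)$, $M(x,e)$. By \eqref{eq:names}, \eqref{eq:g} and \eqref{eq:h}, the letters $g$ and $h$ both send $b$ to $x^{-1}$ and $a$ to $ex^{-1}$. So the identification around the cycle is the identity. In additive notation, the three cones are
\[
C\{a,b\},\qquad C\{-a,\,b-a\},\qquad C\{-b,\,a-b\},
\]
and they tile the plane. By Lemma~\ref{lem:glue}(b), we may arrange that
\begin{equation}\label{eq:triangle}
h=g.
\end{equation}
The face $M_v$ merges with itself along $M(v,f)$ and $M(v,e)$. It becomes a face $\cG'$ over a punctured torus, with group $\langle v\rangle\times\langle f,g\rangle$ and boundary loop
\begin{equation}\label{eq:ucomm}
u=f^{-1}gfg^{-1}.
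\end{equation}

\subsubsection*{Step 4}
Fold $N_u$ by the reflection that exchanges the circles $p$ and $q$. Its fixed arc has both ends on $a$; we take it to contain the chosen arc from the basepoint to $a$. The letter is a meridian $m$:
\begin{equation}\label{eq:m}
m\colon\quad u\mapsto u,\qquad p\mapsto q^{-1}.
\end{equation}
The faces $N_p$ and $\tau N_q$ merge, with crossing element $m$.

\subsubsection*{Step 5}
We now have a face $\cS=M_u\cup N_p\cup\tau N_q$, whose base is a sphere with five holes. To describe its group, conjugate $\pi_1M_u$ by $g^{-1}$ and $\pi_1N_q$ by $m^{-1}$, and put
\[
t=g^{-1}wg,\qquad \bar b=m^{-1}bm,\qquad \bar r=m^{-1}rm.
\]
Recall that $g^{-1}vg=v$ and $g^{-1}xg=b^{-1}$. The fibre of $\cS$ is $p$. The three pairs of pants give the relations $b=vt$, $u^{-1}=rb$ and $u^{-1}=\bar r\bar b$. Hence the boundary loops of the base are $t,\bar b^{-1},\bar r^{-1},r,v$, and they satisfy
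\[
t\,\bar b^{-1}\bar r^{-1}\,r\,v=1.
\]
Identify the base with a round disc with four holes in a row, so that $t$ is the outer boundary, the basepoint lies on $t$, and these loops are the standard generators. Reflection in the diameter between the two middle holes acts by
\[
t\mapsto t^{-1},\qquad \bar r\leftrightarrow r,\qquad \bar b\leftrightarrow v.
\]
Choose this reflection $c$ so that on the corner $M(w,u)=N(a,u)$ the map $c\times\id$ agrees with the one in Step~4. Fold $\cS$ by $c$. The letter is a meridian $m'$, which commutes with $p$ and sends $\bar r\mapsto r$ and $\bar b\mapsto v$. Thus $\lambda=m'm^{-1}$ satisfies
\begin{equation}\label{eq:lambda}
\lambda\colon\quad r\mapsto r,\qquad b\mapsto v,\qquad q\mapsto p^{-1}.
\end{equation}

The corners $N(a,u)$, $M(w,u)$ and their images under $\tau$ now form a closed cycle of four quadrants. The fixed arcs of the two reflections join into a circle, so the fixed set of $\tau$ is a torus. In the quotient, a neighbourhood of this corner, minus the fixed torus, has fundamental group generated by $a$, $u$ and $m$. Therefore
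\begin{equation}\label{eq:mprime}
gm'g^{-1}\in\langle a,u,m\rangle.
\end{equation}

The fold matches $N(q,r)$ to $N(p,r)$, with crossing element $\lambda$. So $N_r$ merges with itself into a face $\cG$ over a punctured torus, with group $\langle r\rangle\times\langle p,\lambda\rangle$ and boundary loop $a=p^{-1}\lambda^{-1}p\lambda$. The fold also matches $N(q,b)$ to $M(v,u)$, with crossing element $g\lambda$.

\subsubsection*{Step 6}
Glue $\cG$ to $\cG'$, with letter $\gamma$:
\begin{equation}\label{eq:gamma}
\gamma\colon\quad r\mapsto v^{-1},\qquad p\mapsto g,\qquad a\mapsto u,\qquad \lambda\mapsto gfg^{-1}.
\end{equation}
The formula for $a$ follows from those for $p$ and $\lambda$, by \eqref{eq:ucomm}. So this isomorphism is admissible. Both bases have area one.

This step completes the \emph{pentagon}
\[
N(a,r),\quad M(w,e),\quad M(x,f),\quad N(q,b),\quad M(v,u).
\]
There are two ways around it from $N(q,b)$ to $N(a,r)$. The one through Steps 2, 3 and 1 has crossing elements with product $v^{-1}g^2$. The one through Steps 5 and 6 has product $\gamma^{-1}g\lambda$. Both send $q\mapsto a^{-1}$ and $b\mapsto r^{-1}$. The five cones, in the order listed, are
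\[
C\{a,r\},\quad C\{-a,\,a+r\},\quad C\{r,\,-a-r\},\quad C\{-a,-r\},\quad C\{-r,a\},
\]
and they tile the plane. By Lemma~\ref{lem:glue}(b), we may arrange that the two products agree:
\begin{equation}\label{eq:pentagon}
\gamma=g\lambda g^{-2}v.
\end{equation}

All twelve faces of $N$ and $M$ have now been used. The following table accounts for their eighteen corners.
\begin{center}
\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|l}
\hline
Corners & Position\\
\hline
$N(a,b),\ M(w,f),\ M(x,e)$ & triangle\\
$N(a,r),\ M(w,e),\ M(x,f),\ N(q,b),\ M(v,u)$ & pentagon\\
$N(a,u),\ M(w,u)$ & between the two folds\\
$N(p,b),\ M(x,u)$; \quad $N(p,u),\ N(q,u)$ & interior of $\cS$\\
$N(p,r),\ N(q,r)$ & interior of $\cG$\\
$M(v,f),\ M(v,e)$ & interior of $\cG'$\\
\hline
\end{tabular}
\end{center}

We have proved:

\begin{proposition}
The six steps produce a closed symplectic four-manifold $(X,\omega)$ with an anti-symplectic involution $\tau$, whose fixed set is a torus.
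\end{proposition}

Let $Q=X/\tau$, and let $F\subset Q$ be the image of the fixed torus.

\subsection{A family of surgeries}\label{ss:family}
In the base of $\cG$, choose a simple closed curve which is freely homotopic to $p$, misses the based loops $p$ and $a$, and crosses the based loop $\lambda$ once. Its preimage in $\cG$ is a torus $\Lambda\subset Q\setminus F$. The two lifts of $\Lambda$ to $X$ are Lagrangian. A bicollar of $\cG$ gives the Lagrangian framing, and we use it to push the fibre $r$ off $\Lambda$.

In the complement of $\Lambda$, all the relations above continue to hold, except for the last one in \eqref{eq:gamma}. In its place, we find that
\begin{equation}\label{eq:mu}
\mu=\lambda\cdot\gamma^{-1}gf^{-1}g^{-1}\gamma
\end{equation}
is a meridian of $\Lambda$. The fibre $r$ is central in the group of the bicollar minus $\Lambda$.

For $k\geq0$, let $Q_k$ be obtained from $Q$ by removing a neighbourhood of $\Lambda$ and regluing $T^2\times D^2$ so as to kill $\mu^{k+1}r^{-k}$. Let $F_k\subset Q_k$ be the copy of $F$, and let $X_k$ be the corresponding double branched cover. Thus $(Q_0,F_0)=(Q,F)$ and $X_0=X$.

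\section{The knot group}\label{sec:group}

Let $\Pi=\pi_1\bigl(Q\setminus(F\cup\Lambda)\bigr)$. It is generated by the groups of the two bricks and by the letters $g,m,m',\gamma$. Besides the relations displayed in \S\ref{ss:six}, we will use the commutation relations of the bricks:
\begin{equation}\label{eq:bricks}
\text{$a,p,q$ commute with $b,u,r$;}\qquad\text{$a,v,x$ commute with $f,u,e$.}
\end{equation}

Call two pairs of elements of $\Pi$ \emph{similar}, and write $\sim$, if they satisfy the same relations among those lying in the commutator subgroup of the free group of rank two. Conjugate pairs are similar. So are $(y,z)$ and $(y,zs)$ whenever $s$ commutes with $y$ and $z$. We obtain three chains:
\begin{gather}
(g,u)\sim(p,a)\sim(u,ex^{-1})\sim(u,e)\sim(u,r),\label{eq:chain1}\\
(b,r)\sim(v,r)\sim(v,a^{-1}),\label{eq:chain2}\\
(v,a)\sim(v,b)\sim(v,va^{-1}).\label{eq:chain3}
\end{gather}
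The first chain uses conjugation by $\gamma$ and then by $g$. The second uses conjugation by $\lambda$. The third uses conjugation by $g$, which fixes $v$ by \eqref{eq:h} and \eqref{eq:triangle}. The remaining steps follow from \eqref{eq:names} and \eqref{eq:bricks}.

\begin{lemma}\label{lem:nil}
The subgroup $\langle g,u\rangle$ is nilpotent of class at most two.
\end{lemma}

\begin{proof}
Say that a pair $(y,z)$ is \emph{good} if $z$ commutes with $y^{-1}zy$, or equivalently with $yzy^{-1}$. This property is preserved by similarity and by inverting $z$.

The pair $(g,u)$ is good, because $g^{-1}ug=p$ commutes with $u$. By \eqref{eq:chain1}, the pair $(u,r)$ is good. Since $b=r^{-1}u^{-1}$, we have $b^{-1}rb=uru^{-1}$, so $(b,r)$ is good. By \eqref{eq:chain2} and \eqref{eq:chain3}, both $(v,a)$ and $(v,va^{-1})$ are good.

Put $z=va^{-1}v^{-1}a$. As $(v,a)$ is good, $a$ commutes with $z$. As $(v,va^{-1})$ is good, $va^{-1}$ commutes with $a^{-1}v$, and hence with $va^{-1}(a^{-1}v)^{-1}=z$. So the commutator $z$ is central in $\langle v,a\rangle$, and this group has class at most two.

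Having class at most two is also preserved by similarity. By \eqref{eq:chain2} it holds for $\langle b,r\rangle=\langle u,r\rangle$, and by \eqref{eq:chain1} it holds for $\langle g,u\rangle$.
\end{proof}

\begin{proposition}\label{prop:Pi}
The group $\Pi$ is generated by $m$ and $r$. The element $\lambda$ is an even power of $m$ which commutes with $r$, and $\mu=\lambda r$.
\end{proposition}

\begin{proof}
The subgroup $\langle g,u\rangle$ contains $p$. By Lemma~\ref{lem:nil}, the commutator $gpg^{-1}p^{-1}=up^{-1}$ is central in it. Hence
\[
g^{-2}pg^2=u^{-2}p^3.
\]
The element $v$ commutes with $u$ and $g$, and so with $p$. Substituting \eqref{eq:pentagon} into $\gamma p\gamma^{-1}=g$, we get
\[
\lambda^{-1}g\lambda=g^{-2}pg^2=u^{-2}p^3.
\]
By \eqref{eq:lambda} we also have $\lambda^{-1}p\lambda=q^{-1}$. Since $u=gpg^{-1}$, and $u$ commutes with $p$ and $q$, it follows that
\[
\lambda^{-1}u\lambda=u^{-2}p^3\,q^{-1}\,p^{-3}u^2=p^3q^{-1}p^{-3}.
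\]
The right-hand side commutes with $r$, and so does $\lambda$. Therefore $u$ commutes with $r$.

By \eqref{eq:chain1}, $g$ commutes with $u$, so that $p=u$. Now \eqref{eq:m} gives $q^{-1}=mpm^{-1}=p$, and hence $a=p^{-1}q^{-1}=1$. By \eqref{eq:gamma},
\[
u=\gamma a\gamma^{-1}=1,\qquad p=q=1,\qquad g=\gamma p\gamma^{-1}=1.
\]
The relations $bur=1$, \eqref{eq:names} and \eqref{eq:g} then give $b=f=v=r^{-1}$ and $e=x=r$.

By \eqref{eq:mprime}, $m'$ is a power of $m$. Both are meridians, so they are nontrivial under the homomorphism $\Pi\to\Z/2$ that defines the double cover. Thus $\lambda=m'm^{-1}$ is an even power of $m$. Finally, \eqref{eq:pentagon} gives $\gamma=\lambda v$, and \eqref{eq:mu} gives $\mu=\lambda\gamma^{-1}v^{-1}\gamma=\lambda r$.
\end{proof}

\begin{corollary}\label{cor:cyclic}
The group $\pi_1(Q_k\setminus F_k)$ is cyclic, generated by a meridian. In particular, $Q_k$ and $X_k$ are simply connected.
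\end{corollary}

\begin{proof}
The surgery adds the relation $1=\mu^{k+1}r^{-k}=\lambda^{k+1}r$. So $r$ becomes a power of $m$.
\end{proof}

\section{The ambient manifold}\label{sec:sphere}

\begin{theorem}\label{thm:sphere}
For every $k$, the manifold $Q_k$ is diffeomorphic to $S^4$.
\end{theorem}

In this section we work in the quotient, and we forget the torus $F_k$ and the symplectic form.

\subsection{Undoing the first gluing}
Cap off the circles $a$ and $w$ in the first factors of $N$ and $M$ by discs $D$ and $D'$. These factors become annuli, and we obtain
\[
\Nh=N\cup(D\times P)\cong S^1\times I\times P,\qquad
\Mh=M\cup(D'\times P)\cong S^1\times I\times P.
\]
The circle factors are $p$ and $v$, respectively. We put hats on the faces that have been enlarged, such as $\Nh_b=N_b\cup(D\times b)$.

Form a closed manifold $Q^\flat$ from $\Nh$ and $\Mh$ as follows.
\begin{itemize}
\item Perform Steps 2--6 and the surgery on $\Lambda$ as before, extending the two reflections over $D$ and $D'$.
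\item In place of Step 1, glue the solid torus $D\times b$ to $D'\times f$, and $D\times r$ to $D'\times e$. On their boundaries use the map of Step~1, which extends because it takes $a$ to $w^{-1}$.
\end{itemize}

\begin{lemma}\label{lem:flat}
The manifold $Q_k$ is obtained from $Q^\flat$ by surgery on a loop.
\end{lemma}

\begin{proof}
Let $Y\subset Q_k$ be the image of $N_a=a\times P$. The circle $a$ is folded onto an arc over the boundary component $u$ of $P$. So $Y$ is the Dehn filling of $S^1\times P$ along one fibre, which is a connected sum of two solid tori. A regular neighbourhood of $Y$ is
\[
Y\times I\cong(S^1\times B^3)\,\natural\,(S^1\times B^3)\,\natural\,(S^2\times D^2).
\]
Surgery on the sphere in the last summand turns it into $\natural^3(S^1\times B^3)$.

On the other hand, $Q_k$ cut open along $Y$ is the complement in $Q^\flat$ of the image of $(D\times P)\cup(D'\times P)$. These two pieces are glued into a disc bundle over a torus with two holes, and folding the discs over its boundary does not change its diffeomorphism type. So the image is also $\natural^3(S^1\times B^3)$. Every diffeomorphism of $\#^3(S^1\times S^2)$ extends over this handlebody~\cite{LP}. Hence surgery on the sphere produces $Q^\flat$, and the dual surgery recovers $Q_k$.
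\end{proof}

\subsection{The two pieces}
Let $\cM$ be the result of performing Step~3 on $\Mh$.

\begin{lemma}\label{lem:M}
The manifold $\cM$ is diffeomorphic to $T^2\times D^2$, and $u$ is null-homotopic in it.
\end{lemma}

\begin{proof}
Let $R\subset\cM$ be the union of collars of the faces $\Mh_f$ and $\Mh_e$. It is a circle bundle with fibre $f$. Step~3 exchanges the circles $w$ and $x$, so the base of $R$ is $P\times I$ with $2$-handles attached along both $w$ and $x$. This base is a ball, and $R\cong S^1\times B^3$.

By \eqref{eq:h}, the two $2$-handles impose the relations $w=1$ and $xf=1$ in $\pi_1R$. Together with $wxv=1$, they give $f=v$. So $v$ generates $\pi_1R$.

The rest of $\cM$ is a copy of $\Mh=S^1\times I\times P$. It meets $R$ over two disjoint annuli in $\partial B^3$. Write $B^3=D^2\times I$, with both annuli parallel in $\partial D^2\times I$. The classes of $v$ over the two annuli agree, since Step~3 takes $v$ to $v$. Because $v$ generates $\pi_1(S^1\times D^2)$, we can change the product structure on this solid torus so that $v$ is the circle factor. After an isotopy of the gluing maps, the circle actions along $v$ on the two parts agree.

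Thus $\cM$ is a principal circle bundle over $(I\times P)\cup(D^2\times I)$. Cutting this base along a disc $D^2\times\{\mathrm{pt}\}$ between the two annuli leaves $I\times P$ with $2$-handles attached along $f$ and $e$, which is a ball. So the base is a solid torus, and $\cM\cong T^2\times D^2$. By \eqref{eq:ucomm}, $u$ is a commutator in the abelian group $\pi_1\cM$.
\end{proof}

Next consider the two folds. The face $\Mh_u$ is $T^2\times I$, so it is a collar of a boundary component of the enlarged face $\widehat\cS$. After conjugating the reflection of Step~5 by an isotopy, we may assume that it exchanges $\Mh_u$ with a collar $C$ of the corner $N(q,b)$ in $N_q$. It then preserves the rest of $N_p\cup N_q$. Let $\cN$ be the result of performing Step~4 on $\Nh$, and then folding this remaining part.

\begin{lemma}\label{lem:N}
We have $\cN\cong S^1\times(V_b\,\#\,V_r)$, where the circle factor is $p$, and $V_b,V_r$ are solid tori with cores $b,r$. The two boundary components of $\cN$ are $\Nh_b\cup C$ and $\cG\cup(D\times r)$.
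\end{lemma}

\begin{proof}
Step~4 turns $\Nh$ into $S^1\times H$, where $H$ is $I\times P$ with the annulus $I\times u$ folded in half. This is the exterior of a trivial two-string tangle, whose strings have meridians $b$ and $r$. Folding a four-holed sphere by a reflection that pairs its holes has the same effect as attaching a second such exterior. In that exterior, an invariant simple closed curve crossing the fixed circle twice bounds a disc.

The simple closed curve $\bar r^{-1}r$ surrounds the two middle holes, so it is such an invariant curve. It is also null-homotopic in $S^1\times H$, because the meridian $m$ is trivial there. Hence it bounds a disc in $H$ as well. The two tangles therefore close up to the two-component unlink, whose exterior is $V_b\,\#\,V_r$. The curve is null-homotopic in the total space on both sides, so the circle bundle is trivial over the separating sphere, and hence trivial. The boundary consists of the faces that have not been folded.
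\end{proof}

\subsection{Proof of Theorem~\ref{thm:sphere}}
Cut $Q^\flat$ along the hypersurface $S^1\times S^2\subset\cN$ given by Lemma~\ref{lem:N}, and fill in two copies of $S^1\times B^3$. Call the result $\widehat Q$, and let $p_b,p_r$ be the two core circles. This operation replaces $\cN$ by the disjoint union of
\[
Z_b=S^1\times V_b\quad\text{and}\quad Z_r=S^1\times V_r,
\]
each of which is a copy of $T^2\times D^2$. The torus $\Lambda$ is parallel to the core torus of $Z_r$. So after the surgery on $\Lambda$, the piece $Z_r$ is still $T^2\times D^2$.

The piece $Z_b$ is attached to $\cM$ along
\[
\bigl(M_x\cup(D'\times f)\bigr)\cup\Mh_u\cong T^2\times I.
\]
This region is matched with $\Nh_b\cup C=\partial Z_b=T^2\times S^1$ cut open along the corner $N(q,b)$, which is parallel to the core of $Z_b$. Attaching $T^2\times D^2$ in this way only adds a collar. By Lemma~\ref{lem:M}, we get $\cM\cup Z_b\cong T^2\times D^2$. We conclude that \emph{$\widehat Q$ is the union of two copies of $T^2\times D^2$ along their boundaries}. In particular, $\pi_1\widehat Q$ is the quotient of $H_1(T^3)=\Z^3$ by the two meridians.

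The circle $p_b$ is homotopic to $u$, so it is null-homotopic by Lemma~\ref{lem:M}. It is thus isotopic, in the complement of $p_r$, to a small unknotted circle. The exterior of $p_b\cup p_r$ is then the connected sum of the exterior of $p_r$ with $S^2\times D^2$. Gluing the two boundary components back together gives
\[
Q^\flat\cong Q'\,\#\,(S^1\times S^3),
\]
where $Q'$ is the result of a surgery on $p_r\subset\widehat Q$.

By Lemma~\ref{lem:flat} and Corollary~\ref{cor:cyclic}, a single loop normally generates $\pi_1Q^\flat$. Hence $H_1(Q')\oplus\Z$ is cyclic, and $H_1(Q')=0$. Since $\pi_1\widehat Q$ is abelian, it is generated by $p_r$. Being a cyclic quotient of $\Z^3$ by two elements, it is infinite cyclic, and the two meridians extend to a basis of $\Z^3$. Taking the third basis element as a circle factor, we see that $\widehat Q$ is the product of $S^1$ with the genus one splitting of $S^3$.

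Surgery on a generator of $\pi_1(S^1\times S^3)$ gives $S^4$, with either framing. So $Q'\cong S^4$ and $Q^\flat\cong S^1\times S^3$. Applying the same fact to the loop of Lemma~\ref{lem:flat}, we obtain $Q_k\cong S^4$. \qed

\section{Seiberg--Witten invariants}\label{sec:sw}

We can now regard the tori $F_k$ as lying in $S^4$. By Corollary~\ref{cor:cyclic} and Alexander duality, their knot groups are infinite cyclic. This proves Theorem~\ref{thm:main}(i).

Each $X_k$ is simply connected, with Euler characteristic four. It is spin and has signature zero, because the branch surface is orientable and null-homologous. By Freedman's theorem~\cite{Fre}, $X_k$ is homeomorphic to $S^2\times S^2$.

For a $\mathrm{spin}^c$ structure $\s$ on such a manifold with $c_1(\s)^2=8$, the unperturbed equations have no reducible solutions for any metric. The Seiberg--Witten invariant $\SW^0(\s)$ for small perturbations is therefore an invariant of the oriented smooth manifold, up to sign. It vanishes on $S^2\times S^2$ with either orientation, by positive scalar curvature.

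\subsection{The symplectic example}
Let $K$ be the canonical class of $(X,\omega)$, and let $\s_\omega$ be its canonical $\mathrm{spin}^c$ structure. We have $K^2=2\chi+3\sigma=8$.

\begin{lemma}\label{lem:genus2}
The manifold $X$ contains an embedded symplectic surface $\Sigma$ of genus two and square zero.
\end{lemma}

\begin{proof}
Choose an interior point $z$ in the first factor of $M$. By isotopies supported in the interiors of the bases, we may assume that the map of bases in Step~3 is the identity near $z$, and that the fixed arc in Step~5 passes through $z$. Step~3 glues $\{z\}\times P$ into a punctured torus, whose boundary is a fibre of $M_u$. Step~5 glues this to its image under $\tau$, giving a closed surface $\Sigma$ of genus two.

The surface is symplectic inside the bricks. Along a face it is tangent to the characteristic direction and transverse to the face, so it remains symplectic when we smooth it there. Moving $z$ slightly along the fixed arc gives a disjoint parallel copy.
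\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
The adjunction formula gives $K\cdot\Sigma=2$. The intersection form has signature $(1,1)$, and $[\Sigma]$ lies in the closure of the component of the positive cone that contains $[\omega]$. Since $K^2>0$ and $K\cdot\Sigma>0$, the class $K$ lies in that component too. Hence $K\cdot[\omega]>0$.

Taubes' theorem~\cite{T1} says that the invariant of $\s_\omega$ is $\pm1$ in the chamber of large perturbations along $\omega$. When $K^2>0$ and $K\cdot[\omega]>0$, this is the chamber of small perturbations; see~\cite{T2,LL}. Thus
\[
\SW^0(X,\s_\omega)=\pm1,
\]
and $X$ is not diffeomorphic to $S^2\times S^2$. Therefore $F_0$ is not the unknotted torus.
\end{proof}

The same calculation determines the real invariant. Since $X/\tau=S^4$, the involution acts by $-1$ on $H^2(X;\Z)$, and $\s_\omega$ carries a real structure~\cite[Section~2]{Bar}. For $b_1=0$, $b^+=1$ and an involution that acts by $-1$ on $H^+$, Baraglia's localization formula~\cite[Section~1.2]{Bar} says that the ordinary and real invariants of a zero-dimensional moduli space agree modulo two, in each chamber. We deduce:

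\begin{corollary}\label{cor:real}
The mod-two real Seiberg--Witten invariant of $(X,\tau,\s_\omega)$ for small perturbations is $1$. For the double branched cover of the unknotted torus, the corresponding invariants are $0$.
\end{corollary}

\subsection{The infinite family}
We use the surgery formula of Morgan--Mrowka--Szab\'o~\cite{MMS}, in the form given in~\cite{FPS}. Let $T$ be a null-homologous torus in a closed four-manifold $W$, with meridian $\mu$. Let $\ell$ be a push-off of a primitive curve on $T$ which is null-homologous in the exterior. Fix a $\mathrm{spin}^c$ structure on the exterior that is trivial on the boundary. For a filling along a slope $\alpha$, let $\Phi(\alpha)$ be the sum of the Seiberg--Witten invariants of all its extensions, using small perturbations when $b^+=1$. Then, with suitable sign conventions,
\begin{equation}\label{eq:MMS}
\Phi(\mu+k\ell)=\Phi(\mu)+k\,\Phi(\ell).
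\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Let $\Lambda_1,\Lambda_2\subset X$ be the lifts of $\Lambda$, and let $X^\circ$ be their exterior. Write $\mu_i,r_i$ for the lifts of $\mu,r$. The class $[\Lambda_i]$ has square zero and is orthogonal to $[\omega]$. Since $b^+(X)=1$, it vanishes. Thus $H_1(X^\circ)$ is free on $\mu_1,\mu_2$.

By Proposition~\ref{prop:Pi}, we have $\mu=\lambda r$, and $\lambda$ is an even power of $m$, so its lifts are trivial in $X^\circ$. Hence $\ell_i=\mu_i-r_i$ is null-homologous in $X^\circ$. The manifold $X_k$ is the filling of $X^\circ$ along $\mu_1+k\ell_1$ and $\mu_2+k\ell_2$.

Let $X'$ be the filling along $\ell_1$ and $\ell_2$. The curves $r_i$ are Lagrangian push-offs, so $X'$ is obtained from $X$ by two Luttinger surgeries. It is therefore symplectic, with a form $\omega'$ that agrees with $\omega$ on $X^\circ$ and makes the new cores Lagrangian~\cite{ADK}. It has $b_1=2$, $\chi=4$ and signature zero, so $b^+(X')=3$.

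Fix the restriction of $\s_\omega$ to $X^\circ$. Its extensions to $X'$ differ from $\s_{\omega'}$ by line bundles $L$ dual to combinations of the two cores, and these satisfy $c_1(L)\cdot[\omega']=0$. By Taubes' theorems~\cite{T1,T2}, such an extension has invariant $\pm1$ if $L$ is trivial, and zero otherwise. So the sum of their invariants is $\pm1$.

The extension to $X_k$ is unique, because the cores are null-homologous there. Call it $\s_k$; it satisfies $c_1(\s_k)^2=8$. Applying \eqref{eq:MMS} to one torus and then to the other, we find integers $A,B$, independent of $k$, such that
\[
\bigl|\SW^0(X_k,\s_k)\bigr|=\bigl|k^2+Ak+B\bigr|.
\]
A manifold homeomorphic to $S^2\times S^2$ has only two $\mathrm{spin}^c$ structures with $c_1^2=8$, for each orientation. Since the right-hand side is unbounded, the $X_k$ represent infinitely many diffeomorphism types.
\end{proof}

\begin{thebibliography}{MMS}

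\bibitem[AP]{AP} A.~Akhmedov and B.~D.~Park, \emph{Homotopy four-spheres, projective planes, and circle surgery}, arXiv:2612.08655.

\bibitem[ADK]{ADK} D.~Auroux, S.~K.~Donaldson and L.~Katzarkov, \emph{Luttinger surgery along Lagrangian tori and non-isotopy for singular symplectic plane curves}, Math. Ann. \textbf{326} (2003), 185--203.

\bibitem[Bar]{Bar} D.~Baraglia, \emph{Exotic embedded surfaces and involutions from Real Seiberg--Witten theory}, Internat. J. Math. \textbf{37} (2026); arXiv:2504.00281.

\bibitem[Bay1]{Bay1} R.~\.I.~Baykur, \emph{Exotic $S^2\times S^2$ candidates that are just fake}, arXiv:2610.04634.

\bibitem[Bay2]{Bay2} R.~\.I.~Baykur, \emph{Small exotic 4-manifolds with signature zero}, arXiv:2611.39081.

\bibitem[Con]{Con} A.~Conway, preprint on the topological unknotting of orientable surfaces of genus one and two (2026); cited as [Con26] in~\cite{Jab}.

\bibitem[CP]{CP} A.~Conway and M.~Powell, \emph{Embedded surfaces with infinite cyclic knot group}, Geom. Topol. \textbf{27} (2023), 739--821.

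\bibitem[FKV]{FKV} S.~M.~Finashin, M.~Kreck and O.~Ya.~Viro, \emph{Non-diffeomorphic but homeomorphic knottings of surfaces in the 4-sphere}, Lecture Notes in Math. \textbf{1346}, Springer, 1988, 157--198.

\bibitem[FPS]{FPS} R.~Fintushel, B.~D.~Park and R.~J.~Stern, \emph{Reverse engineering small 4-manifolds}, Algebr. Geom. Topol. \textbf{7} (2007), 2103--2116.

\bibitem[FS]{FS} R.~Fintushel and R.~J.~Stern, \emph{Pinwheels and nullhomologous surgery on 4-manifolds with $b^+=1$}, Algebr. Geom. Topol. \textbf{11} (2011), 1649--1699.

\bibitem[Fre]{Fre} M.~H.~Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

\bibitem[FQ]{FQ} M.~H.~Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem[Gom]{Gom} R.~E.~Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. \textbf{142} (1995), 527--595.

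\bibitem[Got]{Got} M.~J.~Gotay, \emph{On coisotropic imbeddings of presymplectic manifolds}, Proc. Amer. Math. Soc. \textbf{84} (1982), 111--114.

\bibitem[Hig]{Hig} G.~Higman, \emph{A finitely generated infinite simple group}, J. London Math. Soc. \textbf{26} (1951), 61--64.

\bibitem[Jab]{Jab} M.~Jab\l onowski, \emph{Topological stabilization and algebraic unknotting numbers of 2-knots}, arXiv:2612.06088.

\bibitem[Kaw]{Kaw} A.~Kawauchi, \emph{Ribbonness of a stable-ribbon surface-link, I. A stably trivial surface-link}, Topology Appl. \textbf{301} (2021).

\bibitem[KMT]{KMT} H.~Konno, J.~Miyazawa and M.~Taniguchi, \emph{Involutions, links, and Floer cohomologies}, J. Topol. \textbf{17} (2024).

\bibitem[LP]{LP} F.~Laudenbach and V.~Po\'enaru, \emph{A note on 4-dimensional handlebodies}, Bull. Soc. Math. France \textbf{100} (1972), 337--344.

\bibitem[Li]{Li} J.~Li, \emph{Monopole Floer homology and real structures}, preprint (2022).

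\bibitem[LM]{LM} J.~Li and C.~Manolescu, \emph{Absolute mod-two gradings on framed real monopole Floer homology}, preprint (2026).

\bibitem[LL]{LL} T.-J.~Li and A.~Liu, \emph{Symplectic structure on ruled surfaces and a generalized adjunction formula}, Math. Res. Lett. \textbf{2} (1995), 453--471.

\bibitem[Miy]{Miy} J.~Miyazawa, \emph{A gauge theoretic invariant of embedded surfaces in 4-manifolds and exotic $P^2$-knots}, arXiv:2312.02041.

\bibitem[MMS]{MMS} J.~W.~Morgan, T.~S.~Mrowka and Z.~Szab\'o, \emph{Product formulas along $T^3$ for Seiberg--Witten invariants}, Math. Res. Lett. \textbf{4} (1997), 915--929.

\bibitem[Nak]{Nak} N.~Nakamura, \emph{$\mathrm{Pin}^-(2)$-monopole invariants}, arXiv:1303.4870.

\bibitem[Sym]{Sym} M.~Symington, \emph{A new symplectic surgery: the 3-fold sum}, Topology Appl. \textbf{88} (1998), 27--53.

\bibitem[T1]{T1} C.~H.~Taubes, \emph{The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. \textbf{1} (1994), 809--822.

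\bibitem[T2]{T2} C.~H.~Taubes, \emph{More constraints on symplectic forms from Seiberg--Witten invariants}, Math. Res. Lett. \textbf{2} (1995), 9--13.

\bibitem[TW]{TW} G.~Tian and S.~Wang, \emph{Orientability and real Seiberg--Witten invariants}, Internat. J. Math. \textbf{20} (2009), 573--604.

\bibitem[Wue]{Wue} B.~J.~Wuebben, \emph{Toward an exotic $S^2\times S^2$ and an exotic $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$}, arXiv:2608.17267.

\end{thebibliography}
\end{document}
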